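# Extendible Localization on the Hypercube and its Application to Tight Bounds for the Robust Chow Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how accurately the Chow parameters of a degree-$d$ polynomial threshold function (PTF) on the hypercube must be known in order to determine it to error $\epsilon$. Diakonikolas and Kane proved a dimension-independent bound of Ackermann type, and conjectured that the truth is quasi-polynomial in $1/\epsilon$ for fixed $d$. We disprove this conjecture for every $d\ge2$. For every $d\ge3$ we show that the inverse of the required accuracy is $A_d(\Theta(\log(1/\epsilon)))$, where $A_d$ is the $d$-th function of the Ackermann hierarchy. For cubic PTFs this is a tower of height $\Theta(\log(1/\epsilon))$. The lower bound persists, one level lower, when both functions being compared are PTFs. This yields Ackermann-type sample lower bounds for learning with restricted focus of attention.

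Our upper bound carries to the hypercube a localization scheme developed for robust learning under the Gaussian distribution. That scheme terminates by a descent through ordinals. Our lower bound is a decision list on which such a descent cannot be shortened.

## 1 Introduction

A function $f:\{\pm1\}^n\to\{\pm1\}$ is a degree-$d$ polynomial threshold function (PTF) if $f=\mathrm{sign}(p)$ for a real polynomial $p$ of degree at most $d$. Its Fourier coefficients of degree at most $d$ are its *degree-$d$ Chow parameters*. Chow [Cho61] and Bruck [Bru90] showed that these numbers single out $f$ among all functions with values in $[-1,1]$. An algorithm only sees estimates of them, so applications to learning need a robust form of this theorem.

**Definition 1.1 (Chow Distance and Chow Modulus).** Let $\mathrm{Chow}_d(f,g)$ be the Euclidean distance between the vectors of degree-$d$ Chow parameters of $f$ and $g$. Let $\kappa_d(\epsilon)$ be the infimum of $\mathrm{Chow}_d(f,g)$ over all $n$, all degree-$d$ PTFs $f$ on $\{\pm1\}^n$, and all $g:\{\pm1\}^n\to[-1,1]$ with $\mathbf E|f-g|\ge\epsilon$.

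Diakonikolas and Kane [DK19] proved that $\kappa_d(\epsilon)>0$, with $1/\kappa_d(\epsilon)\le\mathrm{Ackermann}(d+O(1),1/\epsilon)$. They conjectured that the correct dependence is quasi-polynomial, as it is for $d=1$. This leaves the following question.

> *Is $1/\kappa_d(\epsilon)$ quasi-polynomial in $1/\epsilon$ for each fixed $d$? If not, how fast does it grow?*

Let $A_1(j)=2j$ and $A_d(j)=A_{d-1}^{(j)}(1)$, where the superscript denotes iteration and real arguments are rounded down. Thus $A_2(j)=2^j$, and $A_3(j)$ is a tower of $j$ twos.

**Theorem 1.2 (Main Result).** For every $d\ge2$ there are $c,C>0$ such that the following holds for all sufficiently small $\epsilon$. If $d\ge3$, then
$$A_d\big(c\log(1/\epsilon)\big)\le 1/\kappa_d(\epsilon)\le A_d\big(C\log(1/\epsilon)\big).$$
If $d=2$, then $2^{\epsilon^{-c}}\le1/\kappa_2(\epsilon)\le2^{2^{\epsilon^{-C}}}$.

One might hope that the lower bound is an artifact of allowing an arbitrary $g$. Our second result rules this out. In the $d$-RFA (restricted focus of attention) model [BD98], the learner chooses $d$ coordinates before each uniformly random example, and sees only those coordinates and the label.

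**Theorem 1.3 (Indistinguishable PTFs).** For every $d\ge3$ there is $c>0$ such that the following holds for all sufficiently small $\epsilon$ and all $n$ sufficiently large given $d,\epsilon$. There are degree-$d$ PTFs $F,F'$ on $\{\pm1\}^n$ with
$$\Pr[F\ne F']\ge\epsilon\qquad\text{and}\qquad\mathrm{Chow}_d(F,F')\le\delta:=2^{-A_{d-1}(c\log(1/\epsilon))}.$$
Consequently, learning degree-$d$ PTFs in the $d$-RFA model to error less than $\epsilon/2$, with probability $2/3$, requires $\Omega(1/\delta)$ examples.

**Discussion.** Theorem 1.2 refutes the conjecture already for quadratics, and shows that no elementary bound holds for cubics. Its upper bound is also new. It identifies the exact level of the hierarchy, and it replaces the argument $1/\epsilon$ by $\log(1/\epsilon)$. Theorem 1.3 shows that the dependence on $\epsilon$ in the reconstruction and $d$-RFA algorithms of [DK19] is Ackermannian for information-theoretic reasons.

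We leave open the gap of one exponential for $d=2$, and the exact level for pairs of PTFs. Our lower bounds say nothing about the weights needed to approximate a PTF in Hamming distance.

### 1.1 Prior Work

For halfspaces, robust versions of Chow's theorem were proved by Goldberg [Gol06] and by O'Donnell and Servedio [OS11]. De, Diakonikolas, Feldman and Servedio [DDFS14] showed that
$$\epsilon^{O(\log^2(1/\epsilon))}\le\kappa_1(\epsilon)\le\epsilon^{\Omega(\log\log(1/\epsilon))}.$$
For $d\ge2$, the closest work is [DK19]. Its proof builds an ideal of polynomials vanishing on most of the disagreement region, and bounds the length of a chain of such ideals. To our knowledge, that bound has not been improved, and no lower bound beyond quasi-polynomial was known for any fixed $d$. Under the Gaussian distribution the modulus is polynomial [DKS18].

PTFs that need huge weights for *exact* representation were constructed in [Bei94, Hås94, Pod09]. The constraints that force these weights concern exponentially small sets of inputs, so those results do not directly give dimension-independent bounds. We use a variant of Beigel's ODD-MAX-BIT function as a building block. Chains of polynomial ideals can have Ackermannian length [Mor92]. Lower bounds of a similar shape are known for graph and hypergraph regularity [Gow97, MS19].

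### 1.2 Organization

Section 2 outlines the arguments and Section 3 collects standard facts. Section 4 constructs anti-concentrated cells. Section 5 uses them to prove the upper bound. Section 6 gives the lower bound construction, and Section 7 deduces Theorems 1.2 and 1.3.

## 2 Technical Overview

**Prior Work: Chow's Argument.** Let $f=\mathrm{sign}(p)$, $u=(f-g)/2$ and $\mu=|u|$. Since $u$ has the sign of $p$, we have $\langle u,p\rangle=\mathbf E[\mu|p|]$. This bounds the Chow distance from below when $p$ is anti-concentrated under $\mu$. On the hypercube, however, $p$ may be arbitrarily small on the support of $\mu$. One must then remove from $p$ a part that vanishes there, and rescale. Any mass of $\mu$ on which the removed part does not vanish works against the argument.

**Our Approach: Localization via Extendible Decompositions.** We follow the scheme of Diakonikolas, Kane, Kontonis, Liu and Zarifis [DKKLZ24], which has three parts.

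1. Localize to cells on which *every* low-degree polynomial is anti-concentrated.
2. Treat the unresolved region by extending the current decomposition, leaving its earlier parts intact.
3. Prove termination with an ordinal potential weighted by degree, a device that goes back to Kane [Kan12].

Their cells are defined by super non-singular polynomials of Gaussians. Ours are subcubes, so we borrow the scheme but none of their theorems.

### 2.1 Upper Bound via Extendible Localization

We maintain a union $Y$ of cells. A polynomial that is small under $\mu$ must be close to one that vanishes on $Y$. If $\mu$ has noticeable mass outside the common zero set of the polynomials vanishing on $Y$, we add a cell there. The ideal of $Y$ then loses a generator of some degree, and may gain many generators of higher degree. Hence the generator counts decrease lexicographically.

Done naively, this overshoots by two levels of the hierarchy. We save one level by handling all generators of degree $d$ at once, with a linear program. We save the other by noting that generators of degree $d-1$ are only ever multiplied by *linear* forms. For linear forms there is a much cheaper substitute for a cell.

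### 2.2 Lower Bound via Amplifiers

Suppose that every polynomial which nearly sign-represents $f$ has top-degree coefficients $2^\lambda$ times larger than its values on some subcube. Add a selector bit $s$. Keep $f$ on the half $s=1$, and place a PTF $h$ of degree $d-1$, in fresh variables, on the half $s=-1$. The result is again a degree-$d$ PTF, and the subcube loses only half of its measure.

Top-degree coefficients are unaffected by fixing other variables, so they are felt on the new half as well. Because of their size, sign errors there matter even on sets of measure $2^{-\Omega(\lambda)}$. We can therefore take for $h$ the degree-$(d-1)$ construction with $\Omega(\lambda)$ selector bits. This is the recursion that defines $A_d$.

## 3 Preliminaries

### 3.1 Notation and Terminology

Expectations are uniform, $\|\cdot\|$ is the $L_2$ norm, and logarithms are base $2$. We write $\mathcal P_d$ for the multilinear polynomials of degree at most $d$. The symbols $q^{=j}$ and $q^{\le j}$ denote Fourier projections, so $\mathrm{Chow}_d(f,g)=\|(f-g)^{\le d}\|$. We put $\mathrm{Inf}_i(q)=\sum_{S\ni i}\hat q(S)^2$ and $t_-=\max(-t,0)$. The function $\mathrm{clip}(t)$ is the point of $[-1,1]$ nearest to $t$.

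We take $\mathrm{sign}(0)=1$. After adding a small positive constant, we may assume that a polynomial representing a PTF vanishes nowhere on the cube.

Each $A_d$ is increasing, and $A_d(j)\ge2^j$ for $d\ge2$. Since $\lambda\le A_{d+1}(\lambda)=A_d^{(\lambda)}(1)$, we also have
$$A_d^{(m)}(\lambda)\le A_{d+1}(m+\lambda).\tag{1}$$

### 3.2 (Anti-)Concentration Properties of Polynomials

**Fact 3.1 (Hypercontractivity [O'D14, Chapter 9]).** If $q\in\mathcal P_d$, then $\mathbf E[q^4]\le9^d\|q\|^4$ and $\|q\|\le e^d\,\mathbf E|q|$.

**Fact 3.2 (Anti-concentration [CW01, MOO10]).** If $q\in\mathcal P_d$, $\|q\|\ge1/2$ and $\gamma>0$, then
$$\Pr[|q|\le\gamma]\le O_d\Big(\gamma^{1/d}+\gamma^{-4}\sum_i\mathrm{Inf}_i(q)^2\Big).$$

This is the Carbery–Wright inequality combined with the basic invariance principle [O'D14, Chapter 11], applied to a smooth bump supported on $[-2\gamma,2\gamma]$.

**Fact 3.3 (Linear Forms).** Let $I$ be a closed interval of length $2\beta$.

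1. [Erd45] If $|w_1|,\dots,|w_m|>\beta$, then $\Pr[\sum w_ix_i\in I]\le m^{-1/2}$.
2. (Berry–Esseen) If all $|w_i|\le\beta$, then $\Pr[\sum w_ix_i\in I]\le O(\beta/\|w\|_2)$.
3. [Odl88] The common zeros of $j$ linearly independent affine functions have measure at most $2^{-j}$.

### 3.3 Small Solutions of Linear Systems

**Lemma 3.4.** Let $\mathcal F$ be a space of functions on a finite set, spanned by at most $D$ integer-valued functions bounded by $Q\ge1$. Consider finitely many constraints $r(x)\ge b$, $r(x)\le b$ or $r(x)=b$, each with $|b|\le T$. If they have a solution $r\in\mathcal F$, they have one with $\|r\|_\infty\le(DQ)^{D+1}T$.

*Proof.* In terms of the coefficients of $r$, the solutions form a nonempty polyhedron. A minimal face of it is the solution set of some of the constraints, taken as equations. Choose a maximal nonsingular square submatrix of these equations, and set the other unknowns to zero. By Cramer's rule, each coefficient is at most $D!\,Q^{D-1}T$ in absolute value. ∎

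## 4 Anti-concentrated Cells

In this section we show that every weight function of noticeable mass has a subcube on which all low-degree polynomials are anti-concentrated. We then give a quasi-polynomial substitute for affine functions.

### 4.1 Cells for Low-degree Polynomials

**Proposition 4.1 (Cell Lemma).** Let $0<\eta\le1/2$, and let $\nu:\{\pm1\}^n\to[0,1]$ have $\mathbf E\nu\ge\eta$. There is a subcube $B$ of codimension at most $\eta^{-O_d(1)}$ such that
$$\mathbf E[\nu|q|\mid B]\ge\eta^{O_d(1)}\,\|q|_B\|\qquad\text{for all }q\in\mathcal P_d.$$

The proof combines a density increment with a restriction of the influential variables, as in [DSTW14].

*Proof.* We will take $\gamma$ and then $\theta$ to be sufficiently large powers of $\eta$, with exponents depending on $d$. Put $\tau=\theta^2/d$. Choose $B$ maximizing $(1+\tau)^{-\mathrm{codim}B}\,\mathbf E[\nu\mid B]$. Then $\alpha:=\mathbf E[\nu\mid B]\ge\eta$ and $\mathrm{codim}\,B\le2\ln(1/\eta)/\tau$. From now on we work inside $B$.

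Let $\|q\|=1$, and let $H$ be the set of variables of influence at least $\theta$. Then $|H|\le d/\theta$. Let $\rho$ be a uniform assignment to $H$. We make three observations.

- By maximality, $\mathbf E\nu_\rho\le\alpha(1+\tau)^{|H|}\le\alpha(1+2\theta)$ for every $\rho$. The mean of $\mathbf E\nu_\rho$ is $\alpha$, so $\mathbf E\nu_\rho\ge\alpha/2$ except with probability $4\theta$.
- The variable $\|q_\rho\|^2$ has mean $1$ and second moment at most $9^d$. By the Paley–Zygmund inequality, $\|q_\rho\|\ge1/2$ with probability at least $9^{-d}/2$.
- Fact 3.1, applied to the partial derivatives of $q$, gives $\mathbf E_\rho\sum_{i\notin H}\mathrm{Inf}_i(q_\rho)^2\le9^d\sum_{i\notin H}\mathrm{Inf}_i(q)^2\le9^dd\theta$. So this sum is at most $\sqrt\theta$ except with probability $9^dd\sqrt\theta$.

All three events hold with probability at least $9^{-d}/4$. When they do, Fact 3.2 gives
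$$\Pr[|q_\rho|\le\gamma]\le O_d(\gamma^{1/d}+\gamma^{-4}\sqrt\theta)\le\eta/4,$$
and hence $\mathbf E[\nu_\rho|q_\rho|]\ge\gamma\eta/4$. Averaging over $\rho$ finishes the proof. ∎

### 4.2 Cells for Affine Functions

**Proposition 4.2.** Let $0<\eta\le1/2$, and let $\nu:\{\pm1\}^n\to[0,1]$ have $\mathbf E\nu\ge\eta$. There are $Q=2^{O(\log^2(1/\eta))}$ and a space $\Lambda$ of homogeneous linear forms with the following properties.

1. $\Lambda$ is spanned by at most $2\log(1/\eta)$ forms with integer coefficients and sup norm at most $Q$.
2. $\mathbf E[\nu|\ell|]\ge\mathrm{dist}(\ell^{=1},\Lambda)/Q$ for every affine $\ell$.

The main step is a rounding lemma. It is essentially due to [Gol06, DDFS14], and uses the dissociated sets of inverse Littlewood–Offord theory [TV09]. We prove the form that we need.

**Lemma 4.3 (Rounding).** Let $0<\alpha\le1/2$ and $\beta=2^{-C_0\log^2(1/\alpha)}$, for a large absolute constant $C_0$. Suppose that $\ell$ is affine, $\|\ell\|=1$ and $\Pr[|\ell|\le\beta]\ge\alpha$. Then there is an affine $X$ with integer coefficients such that
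$$\|X\|_\infty\le1/\beta,\qquad\langle X,\ell\rangle\ne0,\qquad\Pr[|\ell|\le\beta\text{ and }X\ne0]\le\alpha/8.$$

*Proof.* Write $\ell=w_0+\sum_{i\ge1}w_ix_i$ and $H=\{i\ge1:|w_i|>\beta\}$. By Fact 3.3, $|H|\le\alpha^{-2}$, and the part of $\ell^{=1}$ outside $H$ has norm $O(\beta/\alpha)$.

Let $S\subseteq H$ be maximal such that $|\sum_{a\in S}c_aw_a|>\beta$ for all nonzero $c\in\{0,\pm1\}^S$. Once the other variables are fixed, at most one assignment to $S$ has $|\ell|\le\beta$. Hence $|S|\le\log(1/\alpha)$. By maximality, every $w_i$ with $i\in H$ is within $\beta$ of a $\{0,\pm1\}$-combination of $(w_a)_{a\in S}$.

Let $M=\lceil C_1\alpha^{-3}\rceil$. Dirichlet's theorem gives an integer $1\le b\le M^{|S|+1}$ such that $bw_a$ is within $1/M$ of an integer for all $a\in S\cup\{0\}$. If $C_0$ is large given $C_1$, then $b\beta\le1/M$. So for each $i\in H\cup\{0\}$, the number $bw_i$ is within $(|S|+1)/M$ of an integer $X_i$. Put $X=X_0+\sum_{i\in H}X_ix_i$. For large $C_1$,
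$$\|b\ell-X\|\le\sqrt{|H|+1}\,(|S|+1)/M+O(b\beta/\alpha)\le\alpha/8.$$
Thus $\langle X,\ell\rangle\ge b-\alpha/8>0$. Also $\|X\|_\infty\le(|H|+1)(b+1)\le1/\beta$.

At a point where $|\ell|\le\beta$ and $|b\ell-X|<1/2$, the integer $X$ is zero. By Chebyshev's inequality, the second condition fails with probability at most $\alpha^2/16$. ∎

*Proof of Proposition 4.2.* Take $\alpha=\eta^2/2$ and the corresponding $\beta$. We construct linearly independent affine functions $X_1,X_2,\dots$ such that $\nu_j=\nu\cdot\mathbf 1[X_1=\dots=X_j=0]$ has mean at least $(3/4)^j\eta$. By Fact 3.3 this mean is at most $2^{-j}$. So $(3/2)^j\le1/\eta$, which gives $j\le2\log(1/\eta)$ and $\mathbf E\nu_j\ge\eta^2$.

Suppose that some affine $\ell\perp X_1,\dots,X_j$ with $\|\ell\|=1$ has $\mathbf E[\nu_j|\ell|]<\beta\eta^2/8$. Then $|\ell|\le\beta$ on at least $7/8$ of the mass of $\nu_j$, so Lemma 4.3 applies. It supplies $X_{j+1}$, which is independent of its predecessors because $\langle X_{j+1},\ell\rangle\ne0$. The mass lost is at most $\mathbf E\nu_j/8+\alpha/8\le\mathbf E\nu_j/4$.

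Eventually no such $\ell$ exists. The $X_i$ vanish on the support of $\nu_j$, so every affine $\ell$ then satisfies
$$\mathbf E[\nu|\ell|]\ge(\beta\eta^2/8)\,\mathrm{dist}(\ell,\mathrm{span}\{X_i\}).$$
Take $\Lambda=\mathrm{span}\{X_i^{=1}\}$ and $Q=8/(\beta\eta^2)$. ∎

## 5 Extendible Localization

In this section we prove the upper bounds of Theorem 1.2.

**Theorem 5.1 (Upper Bound).** For all sufficiently small $\epsilon$, we have $1/\kappa_2(\epsilon)\le2^{2^{\epsilon^{-O(1)}}}$, and $1/\kappa_d(\epsilon)\le A_d(O_d(\log(1/\epsilon)))$ for $d\ge3$.

We first define the data that the localization maintains. We then analyze a single step, and finally count the steps.

### 5.1 Global Definitions

Fix $d\ge2$, a nowhere-vanishing $p\in\mathcal P_d$, and $g$ with $\mathbf E|\mathrm{sign}(p)-g|\ge\epsilon$. Put $u=(\mathrm{sign}(p)-g)/2$ and $\mu=|u|$. Then $0\le\mu\le1$, $\mathbf E\mu\ge\epsilon/2$ and $u=\mu\,\mathrm{sign}(p)$. We must bound $\|u^{\le d}\|$ from below.

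Given $J\subseteq[n]$, write points of the cube as $(y,x)$ with $y\in\{\pm1\}^J$. We call $y$ a *leaf*, and we identify sets of leaves with subsets of the cube. Every $q\in\mathcal P_d$ expands as $\sum_Uq_U(y)x^U$ with $\deg q_U\le d-|U|$.

For a set $Y$ of leaves, let $V_j(Y)$ be the space of polynomials in $y$ of degree at most $j$ that vanish on $Y$. Let $\mathrm{cl}_j(Y)$ be their common zero set.

**Definition 5.2 (Partial Localization).** A *state* consists of a set $J$, sets of leaves $\emptyset\ne Y\subseteq Y'\subseteq\mathrm{cl}_{d-2}(Y)$, and a space $\Lambda$ of homogeneous linear forms in $x$. Its *kernel* is
$$\mathcal K=\{q\in\mathcal P_d:\ q(y,\cdot)=0\text{ for all }y\in Y,\quad q(y,\cdot)^{=1}\in\Lambda\text{ for all }y\in Y'\}.$$
For an integer $\lambda\ge2$, the state has *size at most $\lambda$* if the following hold.

- **(S1)** $|J|\le\lambda$, and $\Lambda$ is spanned by at most $\lambda$ integer forms of sup norm at most $2^\lambda$.
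- **(S2)** $\|q\mathbf 1_Y\|\le2^\lambda\,\mathbf E[\mu|q|]$ for all $q\in\mathcal P_d$.
- **(S3)** $\mathrm{dist}(q,\mathcal K)\le2^\lambda\,\mathbf E[\mu|q|]$ for all $q\in\mathcal P_d$.

Let $K=2^{\lambda^{O_d(1)}}$ be the factor $(DQ)^{D+1}$ of Lemma 3.4 for $D=(\lambda+1)^{d+1}$ and $Q=2^\lambda$.

**Lemma 5.3.** If $|J|\le\lambda$ and $Y\ne\emptyset$ satisfies (S2), then the state with $Y'=Y$ and $\Lambda=0$ has size $\lambda^{O_d(1)}$.

*Proof.* Here $\mathcal K$ consists of the polynomials vanishing on $Y$. Let $q\in\mathcal P_d$. By Lemma 3.4, each $q_U$ agrees on $Y$ with a polynomial $q'_U$ of degree at most $d-|U|$ such that
$$\|q'_U\|\le K\max_Y|q_U|\le K2^{\lambda/2}\|q_U\mathbf 1_Y\|.$$
Then $q-\sum_Uq'_Ux^U\in\mathcal K$. Summing squares over $U$ gives $\mathrm{dist}(q,\mathcal K)\le K2^{\lambda/2}\|q\mathbf 1_Y\|$. Now apply (S2). ∎

### 5.2 One Step of Localization

**Proposition 5.4.** There is $C=C(d)$ such that, for every state of size at most $\lambda$, one of the following holds.

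- **(a)** $\|u^{\le d}\|\ge2^{-\lambda^C}$.
- **(b)** There is a state of size at most $\lambda^C$ with the same $J$ and $Y$, and with smaller $\dim V_{d-1}(Y')$.
- **(c)** There is a state of size at most $2^{\lambda^C}$ in which $Y$ has been enlarged by a subcube disjoint from $\mathrm{cl}_{d-2}(Y)$.

*Proof.* Let $Z=\mathrm{cl}_{d-2}(Y)$ and $Z'=\mathrm{cl}_{d-1}(Y')$. Since $V_{d-2}(Y)\subseteq V_{d-1}(Y')$, we have $Z'\subseteq Z$. If $\varphi\in\mathcal K$ and $|U|\ge2$, then $\varphi_U\in V_{d-2}(Y)$. Hence

$$\text{every }\varphi\in\mathcal K\text{ is affine in }x\text{ on each leaf of }Z.\tag{2}$$

Set $\gamma=2^{-\lambda}$, $T=8(1+K)/\gamma$ and $\eta=\big(\gamma/(8(1+KT))\big)^2$. Note that $\log(1/\eta)\le\lambda^{O_d(1)}$.

**Case I: $\mu$ has mass at most $\eta$ outside $Z'$.** We prove (a) by compressing the large part of $p$, in the spirit of [FT87].

Since $p$ vanishes nowhere, $p\notin\mathcal K$. After rescaling, $p=p_0+\varphi$ with $\varphi\in\mathcal K$, $p_0\perp\mathcal K$ and $\|p_0\|=1$.

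Let $\mathcal F\subseteq\mathcal P_d$ be spanned by the monomials in $y$ of degree at most $d$, together with the products of $\Lambda$ with monomials in $y$ of degree at most $d-1$. Every element of $\mathcal F$ that vanishes on $Y$ lies in $\mathcal K$. Define $r\in\mathcal F$ by
$$r(y,\cdot)=\varphi_\emptyset(y)+\Pi_\Lambda\big(\varphi(y,\cdot)^{=1}\big),$$
where $\Pi_\Lambda$ is orthogonal projection. The coefficients of $(\mathrm{Id}-\Pi_\Lambda)\varphi(y,\cdot)^{=1}$ are polynomials in $y$ of degree at most $d-1$ that vanish on $Y'$. So they vanish on $Z'$. Together with (2), this shows that $\varphi=r$ on $Z'$. In particular, $r=0$ on $Y$.

By Lemma 3.4 there is $\tilde r\in\mathcal F$ with $\|\tilde r\|_\infty\le KT$ such that
$$\tilde r=r\ \text{ where }|r|\le T,\qquad\mathrm{sign}(r)\,\tilde r\ge T\ \text{ where }|r|>T.$$
(The function $r$ itself satisfies these constraints.) Then $\tilde r$ vanishes on $Y$, so $\tilde r\in\mathcal K$. Put $\tilde p=p_0+\tilde r$. We have $\|\tilde p\|\le1+KT$, and (S3) gives $\mathbf E[\mu|\tilde p|]\ge\gamma$.

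At every point of $Z'$ with $|p_0|<T$, the polynomials $\tilde p$ and $p$ have the same sign. Where $|p_0|\ge T$ we have $|\tilde p|\le(1+K)|p_0|$. The remaining points therefore contribute little:
$$\mathbf E\big[|\tilde p|\mathbf 1_{|p_0|\ge T}\big]\le\frac{1+K}{T}=\frac\gamma8,\qquad\mathbf E\big[\mu|\tilde p|(1-\mathbf 1_{Z'})\big]\le\sqrt\eta\,\|\tilde p\|\le\frac\gamma8.$$
It follows that $\langle u,\tilde p\rangle\ge\gamma-2(\gamma/8+\gamma/8)=\gamma/2$. So $\|u^{\le d}\|\ge\gamma/(2(1+KT))$, which is (a).

If Case I fails, some leaf $y^*\notin Z'$ has $\mathbf E_x\mu(y^*,x)>\eta$.

**Case II: $y^*\in Z$.** We prove (b). Apply Proposition 4.2 to $\mu(y^*,\cdot)$, obtaining $\Lambda^*$ and $Q^*\le2^{\lambda^{O_d(1)}}$. Replace $Y'$ by $Y'\cup\{y^*\}$ and $\Lambda$ by $\Lambda+\Lambda^*$, and let $\mathcal K^*$ be the new kernel.

Since $y^*\notin Z'$, some $v\in V_{d-1}(Y')$ has $v(y^*)=1$. Thus $\dim V_{d-1}(Y')$ drops. By Lemma 3.4 we may take $\|v\|_\infty\le K$. Conditions (S1) and (S2) hold with size $\lambda^{O_d(1)}$, so it remains to verify (S3).

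Let $q\in\mathcal P_d$, and let $\varphi$ be its projection on $\mathcal K$. Then
$$\|q-\varphi\|\le2^\lambda\,\mathbf E[\mu|q|]\qquad\text{and}\qquad\mathbf E[\mu|\varphi|]\le2^{\lambda+1}\,\mathbf E[\mu|q|].$$
Let $\ell$ be the component of $\varphi(y^*,\cdot)^{=1}$ orthogonal to $\Lambda^*$. By (2) and Proposition 4.2, $\|\ell\|\le Q^*2^\lambda\,\mathbf E[\mu|\varphi|]$. The polynomial $\varphi-v\ell$ lies in $\mathcal K^*$. Hence
$$\mathrm{dist}(q,\mathcal K^*)\le\|q-\varphi\|+K\|\ell\|\le3KQ^*4^\lambda\,\mathbf E[\mu|q|].$$

**Case III: $y^*\notin Z$.** We prove (c). Apply Proposition 4.1 to $\mu(y^*,\cdot)$, obtaining a subcube $B$ inside the leaf $y^*$. Add its fixed coordinates to $J$, giving a set $J^*$ of size at most $\lambda+\eta^{-O_d(1)}$. For all $q\in\mathcal P_d$,
$$\|q\mathbf 1_{Y\cup B}\|\le\|q\mathbf 1_Y\|+\|q|_B\|\le\big(2^\lambda+2^{|J^*|}\eta^{-O_d(1)}\big)\,\mathbf E[\mu|q|].\tag{3}$$
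Now apply Lemma 5.3 to $J^*$ and $Y\cup B$. ∎

### 5.3 Proof of Theorem 5.1

**The potential.** Let $I_j$ be the space of all $q\in\mathcal P_j$ that vanish on $Y$. It can only shrink as $Y$ grows, and $I_0=0$. Define
$$W_j=\mathrm{span}\{v,\ \xi v:\ v\in I_{j-1},\ \xi\text{ a coordinate function}\}\subseteq I_j,\qquad n_j=\dim(I_j/W_j).$$
If $q\in I_j$, then every term $q_Ux^U$ with $U\ne\emptyset$ lies in $W_j$. Hence $I_j=W_j+V_j(Y)$, and so $n_j\le(|J|+1)^j$. While $I_{j-1}$ stays fixed, so does $W_j$, and any shrinking of $I_j$ decreases $n_j$.

A step of type (c) shrinks $I_{d-2}$. It therefore decreases the ordinal $\sum_{j=1}^{d-2}\omega^{d-2-j}n_j$.

**The initial state.** Let $\eta_0=\epsilon/4$. Start with $Y$ equal to a cell for $\mu$ given by Proposition 4.1 with parameter $\eta_0$. Then $n_1=\dim I_1\le\epsilon^{-O_d(1)}$.

Suppose that $n_1>\log(1/\eta_0)$. By Fact 3.3, $\mathrm{cl}_1(Y)$ has measure less than $\eta_0$. So $\mu$ has conditional mean at least $\eta_0$ on some leaf outside it. Add a cell inside that leaf, again with parameter $\eta_0$. This decreases $n_1$ and adds $\epsilon^{-O_d(1)}$ coordinates to $J$.

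We repeat this at most $\epsilon^{-O_d(1)}$ times. By (3) and Lemma 5.3, we reach a state with
$$n_1\le\log(4/\epsilon)\qquad\text{and size at most}\qquad\lambda_0=\epsilon^{-O_d(1)}.$$
We may assume that $\lambda_0$ exceeds any given constant depending on $d$. We now apply Proposition 5.4 repeatedly. When (a) occurs we stop, and call $2^{\lambda^C}$ the final size. The final size is an upper bound on $1/\|u^{\le d}\|$.

**The case $d=2$.** Here $\mathrm{cl}_0(Y)$ is the whole cube, so (c) never occurs. There are at most $\dim V_1(Y)=n_1$ steps of type (b). The logarithm of the final size is therefore at most $\lambda_0^{C^{n_1+1}}\le2^{\epsilon^{-O(1)}}$.

**The case $d\ge3$.** A *round* is a run of steps of type (b), followed by one step of type (a) or (c). A round that starts at size $\lambda$ has at most $(\lambda+1)^d$ steps. It ends at size at most
$$2^{\lambda^{C^{(\lambda+1)^d}}}\le A_2^{(4)}(\lambda).$$

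For $1\le t\le d-2$, a *$t$-phase* starts with a round, and lasts until we stop or $I_{d-1-t}$ shrinks. We claim that a $t$-phase takes size $\lambda$ to size at most $A_{t+1}^{(4)}(\lambda)$.

A $1$-phase is a single round, so the claim holds for $t=1$. A $(t+1)$-phase is a sequence of $t$-phases. During all but the last of them, $I_{d-2-t}$ is fixed and $I_{d-1-t}$ shrinks. So there are at most $n_{d-1-t}+1\le(\lambda+1)^d+1$ of them. By (1), the resulting size is at most
$$A_{t+2}\big(4(\lambda+1)^d+4+\lambda\big)\le A_{t+2}(2^\lambda)\le A_{t+2}^{(4)}(\lambda).$$
This proves the claim.

The whole process consists of at most $n_1+1$ phases with $t=d-2$. Choose $j_0=O_d(\log(1/\epsilon))$ with $\lambda_0\le2^{j_0}\le A_{d-1}^{(j_0)}(1)$. The final size is at most
$$A_{d-1}^{(4n_1+4)}(\lambda_0)\le A_d(4n_1+4+j_0)=A_d\big(O_d(\log(1/\epsilon))\big).\qquad∎$$

## 6 Amplifiers and the Lower Bound

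This section proves the following.

**Theorem 6.1 (Lower Bound).** For every $d\ge2$ there is an integer $C_d$ with the following property. For every $j\ge1$ there are a degree-$d$ PTF $f$ and a polynomial $q\in\mathcal P_d$ such that $g=\mathrm{clip}(q)$ satisfies
$$\mathbf E|f-g|\ge\tfrac14\,8^{-C_dj}\qquad\text{and}\qquad\mathrm{Chow}_d(f,g)\le4\cdot2^{-A_d(j)}.$$

We construct PTFs that force huge coefficients on every polynomial whose sign errors are small on average. We then obtain $g$ by convex minimization. Write $L_f(q)=\mathbf E[(fq)_-]$.

**Definition 6.2 (Amplifier).** A *$(d,k,\lambda)$-amplifier* is a degree-$d$ PTF $f$, together with a subcube $B$ of codimension at most $k$, such that
$$\mathbf E[\,|q|\mid B]\le2^{-\lambda}\|q^{=d}\|+8^kL_f(q)\qquad\text{for all }q\in\mathcal P_d.$$

The property is preserved if $k$ is increased or the *gain* $\lambda$ is decreased.

### 6.1 An Amplifier with Linear Gain

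**Lemma 6.3.** There is an absolute constant $k_0$ such that a $(d,k,k/4)$-amplifier exists for all $d\ge1$ and $k\ge k_0$.

*Proof.* Let $r=\lfloor k/3\rfloor$, and split $x\in\{\pm1\}^{3r}$ into $r$ blocks of three bits. Let $h(x)=(-1)^j$, where $j$ is the last block containing a $-1$, and $j=0$ if there is none. If $m_j(x)$ counts the $-1$'s in block $j$, then $h=\mathrm{sign}(1+\sum_j(-5)^jm_j)$. So $h$ is a halfspace. Let $\chi(w)$ be the product of $d-1$ further bits. Take $f=\chi(w)h(x)$ and $B=\{x=\mathbf 1\}$.

Fix $q\in\mathcal P_d$, and put $m=\mathbf E[\,|q|\mid B]$. The function $\ell(x)=\mathbf E_w[\chi(w)q(w,x)]$ is affine, and $\|\ell^{=1}\|\le\|q^{=d}\|$. Let $L(x)=\mathbf E_w[(fq)_-]$. Then
$$h(x)\ell(x)\ge-L(x),\qquad m=\ell(\mathbf 1)+2L(\mathbf 1),\qquad\sum_xL(x)\le2^kL_f(q).$$

Let $x^j$ equal $-1$ on the first $j$ blocks and $1$ elsewhere. For $a=1,2,3$, let $x^{j,a}$ be $x^{j-1}$ with bit $a$ of block $j$ flipped. Since $\ell$ is affine,
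$$\ell(x^j)=\sum_a\ell(x^{j,a})-2\ell(x^{j-1}).$$
Thus $v_j=(-1)^j\ell(x^j)$ satisfies $v_j\ge2v_{j-1}-\sum_aL(x^{j,a})$. The points $\mathbf 1$ and $x^{j,a}$ are distinct, so iterating gives
$$m\le2^{-r}v_r+2^{k+1}L_f(q).$$
Also $v_r\le|\ell(\mathbf 1)|+2\sqrt k\,\|\ell^{=1}\|\le m+2\sqrt k\,\|q^{=d}\|$. Therefore
$$m\le2^{2-r}\sqrt k\,\|q^{=d}\|+2^{k+2}L_f(q),$$
which suffices for large $k$. ∎

### 6.2 Extending an Amplifier

The next proposition is the heart of the construction. It adds the entire gain of a lower-degree amplifier at the price of one unit of codimension.

**Proposition 6.4 (Extension).** Let $d\ge2$. Suppose that there are a $(d,k,\lambda)$-amplifier and a $(d-1,k',\lambda')$-amplifier, with $\lambda'\ge0$ and $3k'+3d+3\le\lambda$. Then there is a $(d,k+1,\lambda^+)$-amplifier with
$$\lambda^+=\lambda+\lambda'-2d-\log(k+4).$$

*Proof.* Let $(f,B)$ and $(h,B')$ be the two amplifiers, on disjoint variables $x$ and $z$. With a new bit $s$, define
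$$f^+(s,x,z)=\begin{cases}f(x),&s=1,\\h(z),&s=-1,\end{cases}\qquad B^+=\{s=1,\ x\in B\}.$$
If $f=\mathrm{sign}(p)$ and $h=\mathrm{sign}(p')$, then $f^+=\mathrm{sign}(p(x)+M(1-s)p'(z))$ for large $M$. So $f^+$ is a degree-$d$ PTF.

Fix $q\in\mathcal P_d$, and put
$$m=\mathbf E[\,|q|\mid B^+],\qquad N=\|q^{=d}\|,\qquad L=L_{f^+}(q).$$
Let $t(x)$ be the sum of the degree-$d$ terms of $q$ that involve only $x$. Let $t'(z)$ be the sum of those that involve only $z$.

**Step 1: the first amplifier makes $t$ large.** For every fixed $s$ and $z$, the degree-$d$ part of $q(s,\cdot,z)$ is $t$. Apply the first amplifier to $q(1,\cdot,z)$ and average over $z$. This gives
$$m\le2^{-\lambda}\|t\|+2\cdot8^kL.\tag{4}$$

**Step 2: $t$ is felt on the other half.** Let $\bar q(z)=\mathbf E_xq(-1,x,z)$ and $L(z)=\mathbf E_x[(h(z)q(-1,x,z))_-]$. Then $\mathbf E_zL(z)\le2L$. By Fact 3.1, for every $z$,
$$\|t\|\le e^d\,\mathbf E_x|q(-1,x,z)|=e^d\big(h(z)\bar q(z)+2L(z)\big).$$
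Averaging over $z\in B'$ gives
$$\|t\|\le e^d\big(\mathbf E[\,|\bar q|\mid B']+2^{k'+2}L\big).\tag{5}$$

**Step 3: applying the second amplifier.** The polynomial $\tilde q=\bar q-t'$ has degree at most $d-1$. By convexity, $L_h(\tilde q)\le L_h(\bar q)+\|t'\|\le2L+\|t'\|$. Hence
$$\mathbf E[\,|\bar q|\mid B']\le2^{-\lambda'}\|\tilde q^{=d-1}\|+8^{k'}(2L+\|t'\|)+2^{k'}\|t'\|.\tag{6}$$

**Step 4: comparison with $B^+$.** By Fact 3.1, $\|q|_{B^+}\|\le e^dm$. The terms of $t'$ appear unchanged in $q|_{B^+}$, so $\|t'\|\le e^dm$.

Let $S$ be a set of $d-1$ of the $z$-variables, and suppose that $B$ fixes $x_i=b_i$ for $i\in R$, where $|R|\le k$. The coefficient of $z^S$ in $\tilde q$ is $\hat q(S)-\hat q(S\cup\{s\})$. Its coefficient in $q|_{B^+}$ is
$$\hat q(S)+\hat q(S\cup\{s\})+\sum_{i\in R}b_i\,\hat q(S\cup\{i\}).$$
The difference involves only degree-$d$ coefficients of $q$, and different sets $S$ involve different ones. By Cauchy–Schwarz,
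$$\|\tilde q^{=d-1}\|\le e^dm+\sqrt{k+4}\,N.$$

Substituting Step 4 into (6), and then (6) into (5), we obtain
$$\|t\|\le e^d2^{-\lambda'}\sqrt{k+4}\,N+3e^{2d}8^{k'}m+6e^d8^{k'}L.$$
Since $e^2<8$ and $\lambda\ge3k'+3d+3$, inequality (4) now yields
$$m\le e^d\sqrt{k+4}\;2^{-\lambda-\lambda'}N+\tfrac12m+(2\cdot8^k+1)L.$$
Hence $m\le2^{-\lambda^+}N+8^{k+1}L$. ∎

**Corollary 6.5.** For every $d\ge2$ there is an integer $C_d$ such that a $(d,C_dj,A_d(j))$-amplifier exists for all $j\ge1$.

*Proof.* We use induction on $d$. Start from the $(d,k_1,k_1/4)$-amplifier of Lemma 6.3, where $k_1$ is large given $d$, and extend it repeatedly. Each extension below raises $\lambda$ by at least $1$, so $\lambda\ge k/4\ge k_1/4$ throughout. Consequently every $k'\le\lambda/4$ is allowed in Proposition 6.4, and $2d+\log(k+4)\le\lambda/100$.

For $d=2$, extend by the $(1,k',k'/4)$-amplifier with $k'=\lfloor\lambda/4\rfloor$. Then $\lambda^+\ge1.05\lambda$, so fifteen extensions double the gain. We may take $C_2=k_1+15$.

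For $d\ge3$, write $C=C_{d-1}$ and $i=\lfloor\lambda/(4C)\rfloor$, and extend by a $(d-1,Ci,A_{d-1}(i))$-amplifier. Then
$$\lambda^+\ge A_{d-1}\big(\lambda/(4C)\big)\ge4C\lambda.$$
A second extension therefore gives gain at least $A_{d-1}(\lambda)$. After $2j$ extensions the gain is at least $A_{d-1}^{(j)}(1)=A_d(j)$. We may take $C_d=k_1+2$. ∎

### 6.3 Proof of Theorem 6.1

The use of a clipped polynomial to match Chow parameters comes from [TTV09, DDFS14].

Let $(f,B)$ be a $(d,k,\lambda)$-amplifier with $k=C_dj$ and $\lambda=A_d(j)$. Let $\psi(t)=(1+t^2)/2$ for $|t|\le1$, and $\psi(t)=|t|$ otherwise. Then $\psi(t)\ge|t|$ and $\psi'=\mathrm{clip}$. Put $\theta=4^{2-\lambda}$, and let $q\in\mathcal P_d$ minimize
$$\mathbf E[\psi(q)-fq]+\tfrac\theta2\|q\|^2.$$
Comparison with the zero polynomial gives $\|q\|\le\theta^{-1/2}=2^{\lambda-2}$. With $g=\mathrm{clip}(q)$, stationarity says that $(f-g)^{\le d}=\theta q$. Hence $\mathrm{Chow}_d(f,g)\le\sqrt\theta=4\cdot2^{-\lambda}$.

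It remains to bound $\mathbf E|f-g|$ from below. Pointwise, $(f-g)q=|f-g|\cdot fq$. This is zero where $fq\ge1$, at most $|f-g|$ where $0\le fq<1$, and at most $-(fq)_-$ where $fq<0$. Since $\mathbf E[(f-g)q]=\theta\|q\|^2\ge0$, we get
$$L_f(q)\le\mathbf E|f-g|.$$
Suppose that $\mathbf E|f-g|<8^{-k}/4$. The amplifier inequality then gives $\mathbf E[\,|q|\mid B]\le1/2$. Since $|f-g|\ge1-|q|$, this implies $\mathbf E|f-g|\ge2^{-k}/2$, a contradiction. ∎

## 7 Proofs of the Main Theorems

### 7.1 Proof of Theorem 1.2

The upper bounds are Theorem 5.1. For the lower bounds, take the largest $j$ with $8^{-C_dj}/4\ge\epsilon$, so that $j=\Theta_d(\log(1/\epsilon))$. Theorem 6.1 gives $1/\kappa_d(\epsilon)\ge2^{A_d(j)-2}$. For small $\epsilon$ this is at least $A_d(j)$, and for $d=2$ it equals $2^{2^j-2}\ge2^{\epsilon^{-c}}$. ∎

### 7.2 Proof of Theorem 1.3

We turn $g$ into a PTF by adding a random threshold that the Chow parameters cannot see.

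Apply Theorem 6.1 in degree $d-1$, with the largest $j$ such that $8^{-C_{d-1}j}/4\ge3\epsilon$. This gives $f=\mathrm{sign}(p)$ and $g=\mathrm{clip}(q)$ with $p,q\in\mathcal P_{d-1}$. Scale $p$ so that $|p|>1$ everywhere.

Take disjoint sets $S_1,\dots,S_t$, each consisting of $d$ fresh variables $w$. Put
$$\vartheta(w)=\sum_{i=1}^t2^{-i}w^{S_i},\qquad f'(x,w)=\mathrm{sign}(q(x)+\vartheta(w)),\qquad\bar g(x)=\mathbf E_wf'(x,w).$$
The variable $\vartheta$ is uniform on the odd multiples of $2^{-t}$ in $(-1,1)$. Hence $\|\bar g-g\|_\infty\le2^{1-t}$.

With one more bit $s$, define the degree-$d$ PTFs
$$F=\mathrm{sign}\Big(\vartheta+\tfrac{1+s}2\,p+\tfrac{1-s}2\,q\Big),\qquad F'=\mathrm{sign}\Big(\vartheta+\tfrac{1-s}2\,p+\tfrac{1+s}2\,q\Big).$$
Then $F-F'=s\,(f-f')$. Every Fourier term of $f'$ that involves $w$ has degree at least $d$. Therefore
$$\mathrm{Chow}_d(F,F')=\mathrm{Chow}_{d-1}(f,\bar g)\le4\cdot2^{-A_{d-1}(j)}+2^{1-t}.$$
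For fixed $x$, the difference $f-f'$ does not change sign with $w$. So
$$2\Pr[F\ne F']=\mathbf E|f-\bar g|\ge3\epsilon-2^{1-t}.$$
Taking $t$ large and adding irrelevant variables proves the first assertion.

For the second, let $R$ be any set of at most $d$ coordinates, and let $a$ be a uniform point of the cube. The laws of $(a_R,F(a))$ and $(a_R,F'(a))$ are at total variation distance
$$\tfrac12\,\mathbf E\big|\mathbf E[F-F'\mid a_R]\big|\le\tfrac12\,\mathrm{Chow}_d(F,F')\le\delta/2.$$
So the transcripts of a possibly adaptive learner that uses $m$ examples are at distance at most $m\delta/2$. No hypothesis has error less than $\epsilon/2$ against both $F$ and $F'$. A successful learner therefore needs $m\delta/2\ge1/3$. ∎
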